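\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}_{\nu}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Absolute continuity under Kato's condition]{Absolutely continuous spectrum of Laplacians under Kato's condition: a space-time energy function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kato showed that $-\Delta+V$ on $\R^n$ has no eigenvalue above $a^2$ if $\limsup|x||V(x)|=a$. We prove that the spectrum above $a^2$ is purely absolutely continuous, in every dimension and with no symmetry or derivative condition on $V$. In particular, potentials of size $o(1/|x|)$ produce no singular continuous spectrum. The theorem is proved on Riemannian manifolds, where it gives purely absolutely continuous spectrum above $(n-1)^2/4$ under the sharp curvature condition $K_{\rm rad}=-1+o(1/r)$. We also show that on asymptotically hyperbolic manifolds the absolutely continuous spectrum survives all perturbations of curvature and potential that have a decreasing square integrable majorant.
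\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a complete, connected, noncompact Riemannian manifold of dimension $n\ge2$, and let $H=-\Delta+V$, with $V$ real and bounded. Throughout, $M$ contains a relatively compact open set $U$ with smooth boundary whose outward normal exponential map is a diffeomorphism onto $M\setminus\overline U$. We write $r$ for the distance to $U$, $S_r$ for its level sets, $\nabla dr$ for its Hessian, and $\hat g=g-dr\otimes dr$. The radial curvature $K_{\rm rad}$ is the sectional curvature of planes containing $\nabla r$. We ask how fast the potential and the geometry must settle down at infinity for the spectrum to be absolutely continuous.

On $\R^n$, Kato \cite{Kato} proved that there is no eigenvalue above $a^2$ if $\limsup|x||V(x)|=a$. So $V=o(1/|x|)$ excludes positive eigenvalues, while the Wigner--von Neumann example shows that $V=O(1/|x|)$ does not. The classical theorems excluding singular continuous spectrum ask for more. They need an integrable radial majorant such as $|x|^{-1-\epsilon}$ \cite{Agmon,AH}, or information on derivatives \cite{Mourre}. Commutator methods at Kato's level of regularity have given only weak propagation estimates \cite{GM}.

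In one dimension the gap has been closed. Remling \cite{Remling} proved that the spectrum above $4a^2/\pi^2$ is purely absolutely continuous. Kiselev \cite{Kiselev} proved that $V=O(1/x)$ excludes singular continuous spectrum and that no slower rate does. Deift and Killip \cite{DK} showed that $L^2$ potentials preserve the absolutely continuous spectrum. Simon \cite{Simon} conjectured a version of the last result on $\R^n$. It is known under additional oscillation or regularity conditions \cite{Den04,Perelman,DenSurvey} and has an analogue on trees \cite{Den06}, but Becker and Yang \cite{BY} have recently disproved it in general. As far as we know, for $n\ge2$ no nonintegrable majorant of $|V|$ was known to imply either the absence of singular continuous spectrum or the presence of absolutely continuous spectrum.

There is the same gap on manifolds. Kumura \cite{Kum10} excluded eigenvalues above $(n-1)^2/4$ when $K_{\rm rad}+1=o(1/r)$ and showed that this rate is sharp. Liu \cite{Liu} developed Kato's method on manifolds, and found a bound for the eigenvalues in terms of $\Delta r$ and $V$ alone, given some convexity of $r$. Results on absolute continuity, such as \cite{Donnelly,Kum13}, assume faster decay.

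Our first main result is that above the bounds of Kato and Liu there is no singular spectrum of any kind.

\begin{theorem}[\textbf{Critical decay}]\label{main}
Let $V=V_1+V_2$, where $V_2\in C^1$ and
\[
\limsup_{r\to\infty}r|V_1|\le a,\qquad V_2=O(r^{-1}),\qquad \partial_rV_2=O(r^{-2}).
\]
Suppose that $r\nabla dr\ge b\,\hat g$ for large $r$, and that
\[
\limsup_{r\to\infty}\,r\Big|\Delta r-h-\frac{h_1}{r}\Big|\le\delta ,
\]
where $h\ge0$, $h_1\in\R$, $\delta<1$ and $b>\frac12+\delta$. Put
\begin{equation}\label{lam0}
\lambda_0=\frac{h^2}{4}+\frac{(2a+\delta h)^2}{4(1-\delta^2)} .
\end{equation}
Then the spectrum of $H$ contains $(\lambda_0,\infty)$ and is purely absolutely continuous there.
\end{theorem}

\begin{corollary}\label{corE}
Let $V$ be real and bounded on $\R^n$, with $\limsup_{|x|\to\infty}|x||V(x)|=a<\infty$. Then the spectrum of $-\Delta+V$ in $(a^2,\infty)$ is purely absolutely continuous. If $V=o(1/|x|)$, then $\sigma_{\rm sc}=\emptyset$ and $\sigma_{\rm ac}=[0,\infty)$.
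\end{corollary}

\begin{corollary}\label{corH}
Suppose that $\nabla dr\ge0$ on some $S_{r_0}$, that $K_{\rm rad}\le0$ for $r\ge r_0$, and that $\limsup r|K_{\rm rad}+1|\le2A$ with $(n-1)A<1$. Then the spectrum of $-\Delta$ is purely absolutely continuous above
\[
\frac{(n-1)^2}{4}+\frac{(n-1)^4A^2}{4(1-(n-1)^2A^2)} .
\]
If $K_{\rm rad}+1=o(1/r)$, it is purely absolutely continuous above $(n-1)^2/4$, and $\sigma_{\rm sc}=\emptyset$.
\end{corollary}

\begin{corollary}\label{corF}
Suppose that $M$ has a pole and $|K_{\rm rad}|\le 1/(4nr^2)$, where $r$ is the distance to the pole. Then the spectrum of $-\Delta$ is $[0,\infty)$ and is purely absolutely continuous.
\end{corollary}

\begin{remark}
The number \eqref{lam0} is the eigenvalue bound given by \cite[Theorem 1.1]{Liu}, where $b>1+\delta$ is assumed. The decay rates in Corollaries \ref{corE} and \ref{corH} are sharp. At the rate $O(1/r)$ there can be embedded eigenvalues \cite{Kum10,JL1}, and at any slower rate there can be singular continuous spectrum \cite{Kiselev,JL2}. We do not decide whether singular continuous spectrum can occur below $\lambda_0$. We also do not treat the more slowly decaying $V_2$ allowed in \cite{Liu}.
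\end{remark}

Theorem \ref{main} comes from a quantitative statement about waves.

\begin{theorem}[\textbf{Escape estimate}]\label{escape}
Under the assumptions of Theorem \ref{main}, let $\lambda>\lambda_0$ and
\begin{equation}\label{mu}
\max\Big\{\Big(\delta^2+\frac{(2a+\delta h)^2}{4\lambda-h^2}\Big)^{1/2},\ 2+\delta-2b\Big\}<\mu<1 .
\end{equation}
There is an open interval $I\ni\lambda$ such that, for every $\chi\in C_0^\infty(I)$ and every compactly supported $f\in L^2(M)$,
\[
\big\|\one_{\{r\le t/2\}}\,e^{-it\sqrt{H-h^2/4}}\,\chi(H)f\big\|^2=O(t^{\mu-1}),\qquad t\to\infty .
\]
\end{theorem}

The assumptions guarantee that such a $\mu$ exists. Our second main result is an analogue of the Deift--Killip theorem in negative curvature, again without symmetry.

\begin{theorem}[\textbf{Square integrable decay}]\label{L2}
Suppose that the Ricci curvature of $M$ is bounded below and that, for large $r$,
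\[
\nabla dr\ge b\,\hat g,\qquad |\Delta r-h|+|V|\le w(r),
\]
where $b,h>0$ and $w\in L^2(0,\infty)$ is nonincreasing. Then $\sigma_{\rm ac}(H)=[h^2/4,\infty)$. Moreover, for each compact interval $I\subset(h^2/4,\infty)$ there is a compactly supported $f\in L^2(M)$ whose spectral measure $\mathsf m_f$ satisfies
\[
\int_I\log \mathsf m_f'(\lambda)\,d\lambda>-\infty .
\]
\end{theorem}

\begin{corollary}\label{corL2}
Let $M$ be simply connected with sectional curvature $K\le0$. If $|K+1|+|V|\le w(r)$ with $w\in L^2(0,\infty)$ nonincreasing, then $\sigma_{\rm ac}(H)=[(n-1)^2/4,\infty)$.
\end{corollary}

This covers $w=C(1+r)^{-\gamma}$ for all $\gamma>1/2$. The exponent is optimal: by separation of variables and \cite{KLS}, radial random potentials of size $r^{-1/2}$ destroy the absolutely continuous spectrum of hyperbolic space.

Let us describe the method. Energy functions of Kato's type treat one value of $\lambda$ at a time. Such an argument has to allow for potentials like $\sin(2\sqrt\lambda\,r)/(r\log r)$, for which the amplitude of a solution tends to zero, so one cannot expect a limiting absorption principle. We treat nearby values of $\lambda$ together, by building an energy function for the wave equation from the vector field
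\[
(t^2-r^2)^{-\mu/2}\,(t\partial_t+r\partial_r).
\]
Its derivative controls the incoming part of the wave with weight $\frac{t+r}{t-r}$ and the outgoing part with the reciprocal weight. To leading order, the rough parts of $V$ and $\Delta r$ enter only through the product of the two parts. The weights then cancel, and monotonicity reduces to the inequality of Kato and Liu. This gives Theorem \ref{escape}. The decay there is not integrable in time, but we show in \S\ref{secac} that any power rate of escape from a linearly growing region forces absolute continuity.

The multiplier $t\partial_t+r\partial_r$ goes back to Morawetz \cite{Morawetz}. Weights adapted to the light cone are standard for wave equations; see \cite{GLS}, and especially \cite{Alinhac,DR}, which suggested our choice. The proof of Theorem \ref{L2} follows the scheme of Killip \cite{Killip} and Denisov \cite{Den04,Den20}, in which bounds on the Green function at complex energies are combined with subharmonicity. The new point there is that negative curvature supplies a WKB phase with small gradient for every perturbation.

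In \S\ref{secpre} we collect derivative formulas and exclude eigenvalues. In \S\ref{secen} we construct the energy function and prove Theorem \ref{escape}. Theorem \ref{main} and its corollaries are proved in \S\ref{secac}, and Theorem \ref{L2} and Corollary \ref{corL2} in \S\ref{secL2}.

\section{Preliminaries and derivative formulas}\label{secpre}

We change $r$ on a compact set so that it is smooth and $r\ge1$ on $M$. Kumura \cite{Kum97} proved that $\sigma_{\rm ess}(-\Delta)=[h^2/4,\infty)$ if $\Delta r\to h$. Since $V\to0$, in all our theorems
\begin{equation}\label{ess}
\sigma_{\rm ess}(H)=[h^2/4,\infty).
\end{equation}

Let $2\rho=hr+h_1\log r$ and $d\nu=e^{-2\rho}d{\rm vol}$. From now on, integrals and norms on $M$ and on $S_r$ carry the weight $e^{-2\rho}$. Let $\dv$ be the divergence with respect to $\nu$ and $\Delta_\nu=\dv\nabla$. Multiplication by $e^\rho$ makes $H-h^2/4$ unitarily equivalent to
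\[
L=-\Delta_\nu+W,\qquad W=V+\Delta\rho-|\nabla\rho|^2-h^2/4,
\]
on $L^2(\nu)$. Put
\[
q=\Delta_\nu r,\qquad W_2=V_2+\rho''+\rho'^2-h^2/4,\qquad W_1=W-W_2 .
\]
For large $r$ we have $q=\Delta r-h-h_1/r$ and $W_1=V_1+\rho'q$. Until \S\ref{secL2} we work under the assumptions of Theorem \ref{main}. With $\alpha=a+\delta h/2$, they give
\begin{equation}\label{hyp}
\limsup r|q|\le\delta,\quad \limsup r|W_1|\le\alpha,\quad W_2=O(r^{-1}),\quad \partial_rW_2=O(r^{-2}).
\end{equation}
For $\lambda=h^2/4+k^2$ with $k>0$, the condition $\lambda>\lambda_0$ reads
\begin{equation}\label{kcond}
\delta^2+\alpha^2/k^2<1 .
\end{equation}

We write $\langle\cdot,\cdot\rangle$ for the metric, extended bilinearly, $v_r=\langle\nabla v,\nabla r\rangle$, and $\nabla_S$ for the gradient along $S_r$. We use two standard formulas. For large $r$, the divergence theorem gives
\begin{equation}\label{flux}
\frac{d}{dr}\int_{S_r}\langle X,\nabla r\rangle=\int_{S_r}\dv X .
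\end{equation}
For a smooth real vector field $Y$ and $v\in H^2_{\rm loc}$, Rellich's identity is
\begin{multline}\label{rellich}
\dv\big(2\re(Y\bar v\,\nabla v)-|\nabla v|^2Y\big)\\
=2\re(Y\bar v\,\Delta_\nu v)+2\re\langle\nabla_{\nabla v}Y,\nabla\bar v\rangle-|\nabla v|^2\dv Y .
\end{multline}

\begin{lemma}\label{local}
Let $G\in C_0^\infty(\R)$.
\begin{enumerate}
\item If $\Lambda=\Lambda(r)>0$ satisfies $\Lambda(r)\le C_0(1+|r-r'|)^{C_0}\Lambda(r')$ for all $r,r'$, then $\|\Lambda G(L)\Lambda^{-1}\|\le C(G,C_0)$.
\item If $\Lambda_t(r)$ satisfies $|\partial_r\log\Lambda_t|\le Ct^{-\epsilon}$ and $t^{-C}\le\Lambda_t\le t^C$ for some $\epsilon>0$, then $\|\Lambda_tG(L)\Lambda_t^{-1}-G(L)\|\to0$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi_j=\one_{\{j\le r<j+1\}}$, and choose $c$ with $L+c\ge1$. The operator $G(L)$ is the integral of $\cos(s\sqrt{L+c})$ against a Schwartz function of $s$. Finite propagation speed therefore gives
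\[
\|\Pi_iG(L)\Pi_j\|\le C_N(1+|i-j|)^{-N}\quad\text{for all }N .
\]
Schur's test proves (1). For (2), replace $\Lambda_t$ by $\sum_j\Lambda_t(j)\Pi_j$; the ratio of the two tends to $1$ uniformly. The blocks of the difference are then $(\Lambda_t(i)/\Lambda_t(j)-1)\Pi_iG(L)\Pi_j$. The scalar factor is $O(t^{-\epsilon}|i-j|)$ if $|i-j|\le t^\epsilon$, and $O(t^{2C})$ otherwise. Apply Schur's test with $N$ large.
\end{proof}

The next lemma is due to Kato on $\R^n$ and to Liu when $b>1+\delta$. We repeat their argument, with an exponential weight of the kind used by Roze \cite{Roze}, to cover $b>\frac12+\delta$.

\begin{lemma}\label{noeig}
If \eqref{kcond} holds, then $k^2$ is not an eigenvalue of $L$.
\end{lemma}

\begin{proof}
Let $v$ be a real eigenfunction, so that $v\in H^1(\nu)\cap C^1$. For $m\ge0$ put $\phi=m\sqrt r$ and $u=e^\phi v$. For large $r$,
\[
\Delta_\nu u=2\phi'u_r+(\phi''+q\phi'-\phi'^2+W-k^2)u .
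\]
Let $\gamma=r^{-3/4}$ if $m>0$, and $\gamma=0$ if $m=0$. Define
\[
p=k^2-W_2+\phi'^2-\gamma,\qquad F_m(r)=\int_{S_r}\big(u_r^2-|\nabla_Su|^2+pu^2\big).
\]
By \eqref{flux} and \eqref{rellich} with $Y=\nabla r$,
\begin{align*}
r^{1-s}(r^sF_m)'=\int_{S_r}\Big[&(s-rq+4r\phi')u_r^2+\big(2r\nabla dr-(s+rq)\hat g\big)(\nabla u,\nabla u)\\
&+2r(W_1+\phi''+q\phi'-\gamma)uu_r+\big((s+rq)p+rp_r\big)u^2\Big].
\end{align*}
The Hessian term is nonnegative for large $r$ if $s<2b-\delta$.

First take $m=0$ and $s=1$. The other terms are
\[
(1-rq)v_r^2+2rW_1vv_r+\big((1+rq)k^2+o(1)\big)v^2 ,
\]
and this is nonnegative for large $r$ by \eqref{kcond}. So $rF_0$ is eventually nondecreasing. As $F_0$ is integrable, $F_0\le0$ for large $r$.

Next take $1+\delta<s<2b-\delta$. For $r\ge R$, with $R$ independent of $m$, the coefficient of $u_r^2$ is at least $2m\sqrt r$, that of $u^2$ is at least $c(1+m^2/r)$ with $c>0$, and that of $uu_r$ is $O(r^{1/4}+mr^{-1/2})$. Hence $r^sF_m$ is nondecreasing on $[R,\infty)$ for all large $m$. With $N(r)=\int_{S_r}v^2$,
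\begin{equation}\label{Fm}
e^{-2\phi}F_m=F_0+\phi'N'+\int_{S_r}(2\phi'^2-\gamma-q\phi')v^2 .
\end{equation}
By unique continuation, $N(r_1)>0$ for some $r_1\ge R$. By \eqref{Fm} we can fix a large $m$ with $F_m(r_1)>0$, and then $F_m>0$ on $[r_1,\infty)$. For large $r$ the first and last terms on the right of \eqref{Fm} are nonpositive. Thus $N'>0$ for large $r$, which contradicts $v\in L^2(\nu)$.
\end{proof}

\section{Construction of the energy function}\label{secen}

Let $\chi\in C_0^\infty(0,\infty)$, let $f\in L^2(\nu)$ have compact support, and set
\[
v(t)=e^{-it\sqrt L}\chi(L)f,\qquad \mathsf e=|v_t|^2+|\nabla v|^2,\qquad v_\pm=v_t\pm v_r .
\]
Then $v_{tt}=\Delta_\nu v-Wv$. Let $\beta$ be a real function and $Y$ a real vector field, both smooth, depending on $t$, and compactly supported in $M$. Integration by parts and \eqref{rellich} give
\begin{multline}\label{mult}
\frac{d}{dt}\int\big(\beta\mathsf e+2\re(\bar v_t\,Yv)\big)
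=\int\Big[\beta_t\mathsf e+2\re\big(\bar v_t\,(Y_t-\nabla\beta)v\big)\\
-(\dv Y)(|v_t|^2-|\nabla v|^2)
-2\re\langle\nabla_{\nabla v}Y,\nabla\bar v\rangle-2W\re\big(\bar v(\beta v_t+Yv)\big)\Big].
\end{multline}

Since $L$ may have negative spectrum, the spectrally localized wave $v$ can run slightly ahead of the light cone. We first bound this effect.

\begin{lemma}\label{front}
Let $0<\epsilon<1$ and $\ell(t)=t+\frac12t^\epsilon$. For every $N\ge2$ and all $t\in\R$,
\[
\int\big(r-\ell(|t|)\big)_+^N\,(\mathsf e+|v|^2)\le C_N\log(2+|t|).
\]
\end{lemma}

\begin{proof}
By complex conjugation it suffices to treat $t\ge0$. By Lemma \ref{local}(1) and Caccioppoli's inequality, $v$, $\nabla v$ and their time derivatives lie in every polynomially weighted $L^2$ space, locally uniformly in $t$. This settles bounded $t$, and it allows us to use \eqref{mult} with $Y=0$ and $\beta=y^N$, where $y=(r-\ell(t))_+$.

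Let $t$ be large and $P=\int y^N(\mathsf e+W|v|^2)$. Since $|W|\le C/t$ where $y>0$,
\begin{align*}
P'&=-N\int y^{N-1}\big[\ell'(\mathsf e+W|v|^2)+2\re(\bar v_tv_r)\big]\\
&\le-N(\ell'-1)\int y^{N-1}\mathsf e+\frac Ct\int y^{N-1}|v|^2 .
\end{align*}
We have $v=G(L)v_t$ for any $G\in C_0^\infty$ equal to $i\lambda^{-1/2}$ on $\operatorname{supp}\chi$. So Lemma \ref{local}(1) gives
\begin{equation}\label{vvt}
\int y^j|v|^2\le C+C\int y^j|v_t|^2,\qquad j=N-1,N .
\end{equation}
As $t(\ell'-1)\to\infty$, we obtain $P'\le C/t$. Also $P\ge\frac12\int y^N\mathsf e-C$ by \eqref{vvt}. One more use of \eqref{vvt} finishes the proof.
\end{proof}

Fix $\lambda=h^2/4+k^2$ and $\mu$ as in Theorem \ref{escape}. By \eqref{mu} and \eqref{hyp}, there are $c_0\in(0,1)$ and a large $R_0$ such that
\begin{equation}\label{c0}
\big((rq)^2+(rW_1/k)^2\big)^{1/2}\le\mu-c_0,\qquad 2r\nabla dr-(2-\mu+rq)\hat g\ge c_0\hat g
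\end{equation}
for $r\ge R_0$. Let $\epsilon=c_0/40$. For large $t$ and $r\le t+2t^\epsilon$, define
\[
\tau=t+3t^\epsilon,\qquad \sigma=\tau^2-r^2,\qquad \omega=\sigma^{-\mu/2},\qquad \theta=\frac{\tau-r}{\tau+r}.
\]
In this region
\begin{equation}\label{theta}
\tfrac13t^{\epsilon-1}\le\theta\le1,\qquad 0\le\tau'-1\le9\epsilon\theta,\qquad \tau^2/\sigma\le\theta^{-1}.
\end{equation}
Let $\zeta=\zeta_0((r-t)/t^\epsilon)$, where $0\le\zeta_0\le1$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Our energy function is
\begin{equation}\label{E}
E(t)=\int\zeta\omega\Big[\tau\mathsf e+2r\re(\bar v_tv_r)+\big((\tau-r)W_1+\tau W_2\big)|v|^2\Big].
\end{equation}
The rough potential $W_1$ carries the factor $\tau-r$, which is small near the cone. It will never be differentiated.

In the rest of this section, constants $C$ do not depend on $\chi$ or $f$. The terms $O(t^{-\infty})$ and $o(1)$, and the meaning of ``large $t$'', may depend on them.

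\begin{lemma}\label{deriv}
We have $E'(t)=\int\zeta\omega B+O(t^{-\infty})$, where $|B|\le C(\mathsf e+|v|^2)$ for $r\le R_0$, and for $r\ge R_0$
\begin{align}
B={}&-\frac\mu2\big(\theta^{-1}|v_+|^2+\theta|v_-|^2\big)-rq\re(v_+\bar v_-)-2rW_1\re(\bar vv_+)\label{B1}\\
&-\big(2r\nabla dr-(2-\mu+rq)\hat g\big)(\nabla v,\nabla\bar v)\label{B2}\\
&+(\tau'-1)\Big[\mathsf e-\frac{\mu\tau}{\sigma}\big(\tau\mathsf e+2r\re(\bar v_tv_r)\big)\Big]+B_0|v|^2,\label{B3}
\end{align}
with $|B_0|\le C/r$.
\end{lemma}

\begin{proof}
Put $\beta=\omega\tau$ and $Y=\omega r\nabla r$, and apply \eqref{mult} to $\zeta\beta$ and $\zeta Y$. Terms containing a derivative of $\zeta$ are supported in $t+t^\epsilon\le r\le t+2t^\epsilon$ and have polynomially bounded coefficients. They are $O(t^{-\infty})$ by Lemma \ref{front}, and we omit them.

For $r\ge R_0$,
\begin{gather*}
\partial_\tau\beta=\omega\Big(1-\frac{\mu\tau^2}\sigma\Big),\qquad
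\partial_\tau Y-\nabla\beta=-\frac{2\mu\tau r}{\sigma}\,\omega\nabla r,\\
\dv Y=\omega\Big(1+\frac{\mu r^2}\sigma+rq\Big),\qquad
\nabla Y=\omega\Big(1+\frac{\mu r^2}\sigma\Big)dr\otimes dr+\omega r\nabla dr .
\end{gather*}
On these coefficients $\partial_t=\partial_\tau+(\tau'-1)\partial_\tau$. The second summand produces the bracket in \eqref{B3}. The other terms of \eqref{mult} that do not contain $W$ add up to $\omega$ times the sum of \eqref{B2} and
\[
-\frac\mu\sigma\Big[(\tau^2+r^2)(|v_t|^2+|v_r|^2)+4\tau r\re(\bar v_tv_r)\Big]-rq\,(|v_t|^2-|v_r|^2).
\]
The bracket here equals $\frac12(\tau+r)^2|v_+|^2+\frac12(\tau-r)^2|v_-|^2$, and $|v_t|^2-|v_r|^2=\re(v_+\bar v_-)$. This gives the first two terms of \eqref{B1}.

Since $\beta v_t+Yv=\omega((\tau-r)v_t+rv_+)$, the potential term of \eqref{mult} is
\[
-2\omega rW_1\re(\bar vv_+)-\omega(\tau-r)W_1\partial_t|v|^2-W_2(\beta\partial_t+Y)|v|^2 .
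\]
Add the derivative of the potential part of \eqref{E}, and integrate $W_2Y|v|^2$ by parts. What remains is the last term of \eqref{B1} and $B_0|v|^2$, where
\[
\omega B_0=W_1\,\partial_t\big(\omega(\tau-r)\big)+W_2(\beta_t+\dv Y)+YW_2 .
\]
Now
\begin{align*}
\partial_t\big(\omega(\tau-r)\big)&=\tau'\omega\Big(1-\frac{\mu\tau}{\tau+r}\Big),\\
\beta_t+\dv Y&=\omega(2-\mu+rq)+(\tau'-1)\omega\Big(1-\frac{\mu\tau^2}\sigma\Big).
\end{align*}
Both are $O(\omega)$ by \eqref{theta}. Hence $|B_0|\le C/r$ by \eqref{hyp}.

For $r\le R_0$ the same computation applies. There $Y$ and all first derivatives of $\beta$, $Y$ and $\omega(\tau-r)$ are $O(\omega)$, which gives the stated bound.
\end{proof}

Let $\Lambda=\Lambda_t(r)$ equal $(\omega\theta)^{1/2}$ for $r\le t+2t^\epsilon$, and extend it continuously as a constant for larger $r$. Then $|\partial_r\log\Lambda|\le t^{-\epsilon}$, so Lemma \ref{local}(2) applies. Put $z=v-\frac ikv_t$ and
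\[
Z(t)=\|\Lambda v_t\|^2,\qquad
\mathcal R(t)=\|\Lambda z\|^2+\int\frac{\zeta\omega}{r}|v|^2+\int_{r\le R_0}\omega(\mathsf e+|v|^2).
\]

\begin{lemma}\label{mono}
For large $t$,
\[
E'\le-\frac{c_0}2Z+C\mathcal R+O(t^{-\infty}),\qquad E\ge\tau(Z-C\mathcal R)-O(t^{-\infty}).
\]
\end{lemma}

\begin{proof}
Let $r\ge R_0$. Since $v=\frac i{2k}(v_++v_-)+z$,
\[
2\re(\bar vv_+)=k^{-1}\im(v_+\bar v_-)+2\re(\bar zv_+).
\]
By \eqref{c0} and the Cauchy--Schwarz inequality,
\[
\Big|rq\re(v_+\bar v_-)+\frac{rW_1}{k}\im(v_+\bar v_-)\Big|
\le\frac{\mu-c_0}2\big(\theta^{-1}|v_+|^2+\theta|v_-|^2\big).
\]
Set $\mathsf d=\frac12(\theta^{-1}|v_+|^2+\theta|v_-|^2)+|\nabla_Sv|^2$, so that $\mathsf d\ge\theta\mathsf e$. We also have
\begin{equation}\label{pos}
\tau\mathsf e+2r\re(\bar v_tv_r)\ge(\tau-r)\mathsf e\ge\tau\theta\mathsf e .
\end{equation}
By \eqref{theta} and \eqref{pos}, the first term of \eqref{B3} is at most $9\epsilon\theta\mathsf e\le\frac{c_0}4\mathsf d$. Finally, $2r|W_1||z||v_+|\le\frac{c_0}4\mathsf d+C\theta|z|^2$. Altogether,
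\[
B\le-\frac{c_0}2\theta|v_t|^2+C\theta|z|^2+\frac Cr|v|^2 .
\]
By Lemma \ref{front}, $\int\zeta\omega\theta|v_t|^2=Z+O(t^{-\infty})$, and the region $r\le R_0$ contributes $O(\mathcal R)$. This proves the first inequality. The second follows from \eqref{pos} and $|W_1|+|W_2|\le C/r$.
\end{proof}

\begin{lemma}\label{absorb}
For every $\eta>0$ there is an open interval $I\ni k^2$ such that, if $\chi\in C_0^\infty(I)$, then $\mathcal R\le\eta Z$ for large $t$.
\end{lemma}

\begin{proof}
Fix $R\ge R_0$. Since $r\theta\ge\frac14\min(r,\tau-r)$, we have $1/r\le4\theta/R$ for $R\le r\le t+2t^\epsilon$ and large $t$. On $\{r\le2R\}$, both $\omega$ and $\Lambda^2$ equal $t^{-\mu}(1+o(1))$. With Caccioppoli's inequality we get
\[
\mathcal R\le\|\Lambda z\|^2+\frac4R\|\Lambda v\|^2+C\sum_{u\in\{v,\,v_t,\,Lv\}}\|\one_{\{r\le2R\}}\Lambda u\|^2 ,
\]
with $C$ independent of $R$.

Each of $z,v,v_t,Lv$ has the form $G(L)v_t$ with $G\in C_0^\infty(I)$ and $\sup|G|\le C$. For $z$ we can take $G=i(\lambda^{-1/2}-k^{-1})$ on $\operatorname{supp}\chi$, with $\sup|G|\le C|I|$. By Lemma \ref{local}(2),
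\[
\|\Lambda G(L)v_t-G(L)\Lambda v_t\|\le o(1)\,Z^{1/2}.
\]
Therefore $\|\Lambda v\|^2\le CZ$, and
\[
\mathcal R\le C\Big(|I|^2+R^{-1}+\|\one_{\{r\le2R\}}\one_I(L)\|^2+o(1)\Big)Z .
\]
The operator $\one_{\{r\le2R\}}\one_{[0,k^2+1]}(L)$ is compact. By Lemma \ref{noeig}, the projections $\one_I(L)$ tend strongly to zero as $I$ shrinks to $\{k^2\}$. Hence $\|\one_{\{r\le2R\}}\one_I(L)\|\to0$. Choose $R$ large, and then $I$ small.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{escape}}]
Take $\eta$ small in Lemma \ref{absorb}. By Lemma \ref{mono}, $E'\le O(t^{-2})$, so $E$ is bounded above, and then $Z=O(1/t)$. We have $\|\Lambda v\|^2\le CZ$, and $\Lambda^2\ge t^{-\mu}/C$ on $\{r\le t/2\}$. Thus $\|\one_{\{r\le t/2\}}v\|^2=O(t^{\mu-1})$.
\end{proof}

\section{Proof of Theorem \ref{main} and its corollaries}\label{secac}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $k$ satisfy \eqref{kcond}, and let $I\ni k^2$ be the interval just found. Take a real $\chi\in C_0^\infty(I)$ and a compactly supported $f$. Write $(\cdot,\cdot)$ for the inner product of $L^2(\nu)$, linear in the second entry. The function
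\[
\Phi(t)=(f,v(t))
\]
is the Fourier transform of $\chi$ times the spectral measure of $f$, in the variable $\sqrt\lambda$. Let $\mathcal A$ be the space of Fourier transforms of functions in $L^1(\R)$, with the norm inherited from $L^1$. We will show that $\Phi\in\mathcal A$.

Choose a real $\tilde\chi\in C_0^\infty(I)$ equal to $1$ on $\operatorname{supp}\chi$, and let $u(s)=e^{-is\sqrt L}\tilde\chi(L)f$. For every $T$,
\[
\Phi(t)=\big(u(T-t),\one_{\{r\le T/2\}}v(T)\big)+\big(u(T-t),\one_{\{r>T/2\}}v(T)\big)=:\Phi_1(t)+\Phi_2(t).
\]
By the spectral theorem, $\Phi_1$ is the Fourier transform of a complex measure. By Theorem \ref{escape}, its total variation is at most
\[
C\|\one_{\{r\le T/2\}}v(T)\|\le CT^{(\mu-1)/2}.
\]
By Lemma \ref{front} applied to $u$, both $\Phi_2$ and $\Phi_2'$ are $O(T^{-\infty})$ for $|t-T|\le T/4$.

Let $T_j=(5/4)^j$, and choose $\varphi\in C_0^\infty(\frac34,\frac54)$ with $\sum_{j\in\mathbb Z}\varphi(t/T_j)=1$ for $t>0$. The norm of $\mathcal A$ is dilation invariant, and it is dominated by the $H^1(\R)$ norm. The Fourier transform of a measure multiplies $\mathcal A$ with norm at most the total variation. Hence, for large $T$,
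\[
\|\varphi(\cdot/T)\Phi\|_{\mathcal A}\le C\|\varphi\|_{\mathcal A}\,T^{(\mu-1)/2}+C\|\varphi(\cdot/T)\Phi_2\|_{H^1}\le CT^{(\mu-1)/2}.
\]
Since $\mu<1$, this is summable over $T=T_j$, $j\ge j_0$. Negative times are covered by $\Phi(-t)=\overline{\Phi(t)}$, and what is left of $\Phi$ belongs to $C_0^\infty(\R)$. So $\Phi\in\mathcal A$.

It follows that the spectral measure of $f$ is absolutely continuous on $I$. Such $f$ are dense and $k$ was arbitrary, so $H$ has no singular spectrum in $(\lambda_0,\infty)$. The remaining assertion is \eqref{ess}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{corE}}]
Take $U$ to be a ball, $h=\delta=0$, $h_1=n-1$ and $b=3/4$. The negative spectrum is discrete by \eqref{ess}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{corH}}]
Let $s(r)$ be the largest or the smallest principal curvature of $S_r$ along a radial geodesic. The Riccati equation gives $s'\ge-s^2$, so $s\ge0$ for $r\ge r_0$. If $|K_{\rm rad}+1|\le w(r)$, it also gives $|s'+s^2-1|\le w$ almost everywhere. Thus
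\begin{equation}\label{ric}
|s-1|'\le-(1+s)|s-1|+w .
\end{equation}
With $w=(2A+o(1))/r$, we get first $s\to1$ and then $\limsup r|s-1|\le A$, uniformly in the geodesic. Apply Theorem \ref{main} with $h=n-1$, $h_1=a=0$, $\delta=(n-1)A$ and $b=2$, and use \eqref{ess}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{corF}}]
With $s$ as above, $x=rs$ satisfies $x(0)=1$ and $|rx'-x+x^2|\le1/(4n)$. So $x$ stays in $[b_-,b_+]$, where $b_\pm=\frac12(1+\sqrt{1\pm1/n})$. Take $a=h=0$, $h_1=(n-1)(b_++b_-)/2$, and
\[
\delta=\frac{(n-1)(b_+-b_-)}2<\frac12\Big(1-\frac1n\Big)<b_--\frac12 .
\]
Theorem \ref{main} applies with $U$ a ball about the pole and $b$ slightly less than $b_-$, and $\lambda_0=0$. Zero is not an eigenvalue, because the volume is infinite.
\end{proof}

\section{Proof of Theorem \ref{L2} and Corollary \ref{corL2}}\label{secL2}

We use the notation of \S\ref{secpre} with $h_1=0$, so that $W=V+hq/2$ for large $r$. We may assume $w>0$. Replace $w$ by a large multiple of $\int_0^\infty w(s)\operatorname{sech}(b(r-s)/2)\,ds$. Then $w$ is smooth, positive, square integrable and tends to zero, and
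\[
|q|+|W|\le w\ \text{ on }M,\qquad |w'|\le\tfrac b2w,\qquad |w''|\le Cw .
\]
The first lemma provides the phase.

\begin{lemma}\label{phase}
For large $r$ there are a real function $\Omega$ and a real vector field $Q$ such that
\[
W=\partial_r\Omega+\dv Q,\qquad |\nabla\Omega|+|Q|\le Cw .
\]
\end{lemma}

\begin{proof}
Let $P_t=e^{t\Delta_\nu}$. The Bakry--\'Emery tensor ${\rm Ric}+h\nabla dr$ is bounded below. The reverse local Poincar\'e inequality \cite[Theorem 4.7.2]{BGL} therefore gives
\[
|\nabla P_tW|^2\le Ct^{-1}P_t(W^2),\qquad 0<t\le1 .
\]
Since $\Delta_\nu w^2\le Cw^2$, we have $P_t(w^2)\le e^{Ct}w^2$. Hence $|\nabla P_tW|\le Ct^{-1/2}w$ and $|P_1W|\le Cw$.

Put $Q=-\nabla\int_0^1P_tW\,dt$. Then $|Q|\le Cw$ and $\dv Q=W-P_1W$. In normal coordinates $(r,\xi)$, $\xi\in\partial U$, put
\[
\Omega(r,\xi)=\int_{r_0}^r(P_1W)(s,\xi)\,ds ,
\]
with $r_0$ large. Since $\nabla dr\ge b\hat g$, a vector tangent to $\partial U$ that has unit length on $S_r$ has length at most $e^{-b(r-s)}$ on $S_s$, for $r_0\le s\le r$. Thus
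\[
|\nabla_S\Omega|\le C\int_{r_0}^re^{-b(r-s)}w(s)\,ds\le Cw(r).\qedhere
\]
\end{proof}

Fix $0<k_1<k_2$, and let $k$ range over
\[
\mathcal D=\{k_1\le\re k\le k_2,\ 0<\im k\le2\}.
\]
Put $y=\im k$ and $\kappa=y/|k|^2$. Suppose that $v\in H^1(\{r>R\},\nu)$ solves $Lv=k^2v$ for $r>R$ and is $C^1$ up to $S_R$. Then $\psi=e^{-ikr}v$ satisfies
\begin{equation}\label{psi}
\Delta_\nu\psi+2ik\psi_r+ikq\psi=W\psi .
\end{equation}
Define
\begin{gather*}
J=e^{\kappa\Omega}\Big(|\psi|^2(\nabla r+\kappa Q)+\im(k^{-1}\bar\psi\nabla\psi)\Big),\\
j(r)=\int_{S_r}\langle J,\nabla r\rangle,\qquad N(r)=\int_{S_r}e^{\kappa\Omega}|\psi|^2,\qquad D(r)=\int_{S_r}e^{\kappa\Omega}|\nabla\psi|^2 .
\end{gather*}

\begin{lemma}\label{upper}
There are $R_1$ and $C$, independent of $k\in\mathcal D$, $v$ and $R$, such that for $r\ge R\ge R_1$
\begin{gather}
|j'+\kappa D|\le\kappa\big(\tfrac1{10}D+Cw^2N\big),\label{ja}\\
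N\le2j+CD,\qquad j\le2N+CD,\label{jb}\\
0\le j(r)\le Cj(R),\qquad \kappa\int_R^\infty D\,dr\le Cj(R).\label{jc}
\end{gather}
\end{lemma}

\begin{proof}
Multiply \eqref{psi} by $\bar\psi/k$ and take imaginary parts. This gives
\[
\dv\big(|\psi|^2\nabla r+\im(k^{-1}\bar\psi\nabla\psi)\big)=-\kappa\big(|\nabla\psi|^2+W|\psi|^2\big).
\]
By Lemma \ref{phase}, the term containing $W$ cancels in $\dv J$:
\[
\dv J=\kappa e^{\kappa\Omega}\Big(-|\nabla\psi|^2+\langle Q,\nabla|\psi|^2\rangle+\langle\nabla\Omega,\im(k^{-1}\bar\psi\nabla\psi)+\kappa|\psi|^2Q\rangle\Big).
\]
Now \eqref{flux} gives \eqref{ja}. For $R_1$ large, $|j-N|\le\frac1{10}N+|k|^{-1}\sqrt{ND}$. This implies \eqref{jb}, and also $D\ge-3.6|k|^2j$. Insert \eqref{jb} in \eqref{ja} and enlarge $R_1$ to get
\begin{equation}\label{jd}
j'\le\kappa\big(-0.8D+Cw^2j\big).
\end{equation}

Suppose $j$ is negative somewhere. From that point on $j'\le2.88\,yj$, so $-j\ge ce^{2.88yr}$ with $c>0$. But $v\in H^1$ and $\Omega=o(r)$, so $je^{-2.5yr}$ is integrable. This is a contradiction. Hence $j\ge0$, and \eqref{jc} follows from \eqref{jd}, Gronwall's inequality and $w\in L^2$.
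\end{proof}

Let $k_0=\frac12(k_1+k_2)+i$.

\begin{lemma}\label{lower}
There is a compactly supported $f\in L^2(\nu)$ such that, for $k=k_0$ and $v=(L-k_0^2)^{-1}f$,
\[
\liminf_{T\to\infty}\frac1T\int_T^{2T}N\,dr>0 .
\]
\end{lemma}

\begin{proof}
Let $R$ be large. Since $k_0^2$ is not real, $Lv=k_0^2v$ has an $H^1$ solution on $\{r>R\}$ with $v=1$ on $S_R$. Extend it to a function in $H^2_{\rm loc}(M)$, and put $f=(L-k_0^2)v$. Consider the energy function
\[
F(r)=\int_{S_r}e^{\kappa\Omega}\big(|\psi_r|^2-|\nabla_S\psi|^2\big).
\]
By \eqref{flux}, \eqref{rellich} and \eqref{psi},
\[
F'\ge\int_{S_r}e^{\kappa\Omega}\Big(4|\psi_r|^2+2b|\nabla_S\psi|^2-Cw|\nabla\psi|^2-Cw|\psi||\psi_r|\Big)\ge cD-Cw^2N
\]
for some $c>0$. We have $F(R)\ge0$, because $\psi$ is constant on $S_R$. Also $|F|\le D$ is integrable by \eqref{jc}. Integrating, and using \eqref{jb} and \eqref{jc}, we find
\[
c\int_R^\infty D\,dr\le C\int_R^\infty w^2N\,dr\le C\Big(\int_R^\infty w^2dr+\sup_{r\ge R}w^2\Big)j(R).
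\]
For $R$ large, \eqref{ja} now gives $j(r)\ge\frac12j(R)$ for all $r\ge R$. Moreover $j(R)>0$, since otherwise $j$, $D$ and $N$ would vanish identically by \eqref{jb} and \eqref{jc}. The lemma follows from $2N\ge j-CD$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{L2}}]
Take this $f$, let $v_k=(L-k^2)^{-1}f$, and define
\[
A_T(k)=\frac1T\int_{T\le r\le2T}\Big|\exp\Big(-ikr+\frac{i\Omega}{2k}\Big)v_k\Big|^2=\frac1T\int_T^{2T}N\,dr .
\]
This is the squared norm of a holomorphic vector function of $k$, so $\log A_T$ is subharmonic. Put $\Theta(k)=\im(f,v_k)=\im(k^2)\|v_k\|^2$. For large $T$ we have three bounds, with constants independent of $T$.
\begin{enumerate}
\item $A_T(k_0)\ge c>0$, by Lemma \ref{lower}.
\item $A_T(k)\le Cy^{-3}$ on $\mathcal D$. Indeed, for a fixed $R$ beyond $\operatorname{supp}f$, elliptic estimates give $j(R)\le C\|v_k\|^2\le Cy^{-2}$. Then apply \eqref{jb} and \eqref{jc}.
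\item $A_T(k)\le CT^{-1}\|v_k\|^2\le C\Theta(k)$ when $y=1/T$, because $|\Omega|\le Cr$.
\end{enumerate}

Consider the harmonic measure of the rectangle $\mathcal D\cap\{y\ge1/T\}$ at $k_0$. Its density is bounded above, and it is bounded below on the part of the bottom side lying over any compact interval $I'\subset(k_1,k_2)$. Both bounds are uniform in $T$. By (2), the other three sides contribute at most $C$ to the mean of $\log A_T$. On the bottom side, $\int_{k_1}^{k_2}\Theta(x+i/T)\,dx\le C$, which controls $\log^+\Theta$. So (1), (3) and the submean inequality give
\[
\int_{I'}\log^-\Theta(x+i/T)\,dx\le C(I').
\]
As $T\to\infty$, $\Theta(x+i/T)$ tends for almost every $x$ to $\pi$ times the density at $x^2$ of the spectral measure of $f$ for $L$. Fatou's lemma gives the logarithmic bound in the theorem. Since $k_1,k_2$ are arbitrary, $[h^2/4,\infty)\subset\sigma_{\rm ac}(H)$. Equality follows from \eqref{ess}.
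\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{corL2}}]
Take $U$ to be a geodesic ball. The curvature is bounded, and \eqref{ric} gives $|\nabla dr-\hat g|\le Ce^{-r/2}+w(r/2)$ for large $r$. The right side is nonincreasing and square integrable, so Theorem \ref{L2} applies with $h=n-1$ and $b=1/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agmon} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975), 151--218.

\bibitem{AH} S. Agmon and L. H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. 30 (1976), 1--38.

\bibitem{Alinhac} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001), 597--618.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

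\bibitem{BY} S. Becker and M. Yang, \emph{Lenses make many points: Pure point spectrum disproves Simon's $L^2$ conjecture}, arXiv:2610.31637.

\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}, XVIth International Congress on Mathematical Physics, World Scientific, 2010.

\bibitem{DK} P. Deift and R. Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. 203 (1999), 341--347.

\bibitem{Den04} S. Denisov, \emph{Absolutely continuous spectrum of multidimensional Schr\"odinger operator}, Int. Math. Res. Not. (2004), no. 74.

\bibitem{Den06} S. Denisov, \emph{On the preservation of absolutely continuous spectrum for Schr\"odinger operators}, J. Funct. Anal. 231 (2006), 143--156.

\bibitem{DenSurvey} S. Denisov, \emph{Multidimensional $L^2$ conjecture: a survey}, arXiv:1203.4255.

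\bibitem{Den20} S. Denisov, \emph{Spatial asymptotics of Green's function and applications}, J. Spectr. Theory 10 (2020).

\bibitem{Donnelly} H. Donnelly, \emph{Spectrum of the Laplacian on asymptotically Euclidean spaces}, Michigan Math. J. 46 (1999), 101--111.

\bibitem{GLS} V. Georgiev, H. Lindblad and C. Sogge, \emph{Weighted Strichartz estimates and global existence for semilinear wave equations}, Amer. J. Math. 119 (1997), 1291--1319.

\bibitem{GM} S. Gol\'enia and M.-A. Mandich, \emph{Propagation estimates for one commutator regularity}, Integral Equations Operator Theory 90 (2018).

\bibitem{JL1} S. Jitomirskaya and W. Liu, \emph{Noncompact complete Riemannian manifolds with dense eigenvalues embedded in the essential spectrum of the Laplacian}, Geom. Funct. Anal. 29 (2019), 238--257.

\bibitem{JL2} S. Jitomirskaya and W. Liu, \emph{Noncompact complete Riemannian manifolds with singular continuous spectrum embedded into the essential spectrum of the Laplacian, I. The hyperbolic case}, Trans. Amer. Math. Soc. 373 (2020).

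\bibitem{Kato} T. Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. 12 (1959), 403--425.

\bibitem{Killip} R. Killip, \emph{Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum}, Int. Math. Res. Not. (2002), no. 38.

\bibitem{Kiselev} A. Kiselev, \emph{Imbedded singular continuous spectrum for Schr\"odinger operators}, J. Amer. Math. Soc. 18 (2005), 571--603.

\bibitem{KLS} A. Kiselev, Y. Last and B. Simon, \emph{Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators}, Comm. Math. Phys. 194 (1998), 1--45.

\bibitem{Kum97} H. Kumura, \emph{On the essential spectrum of the Laplacian on complete manifolds}, J. Math. Soc. Japan 49 (1997), 1--14.

\bibitem{Kum10} H. Kumura, \emph{The radial curvature of an end that makes eigenvalues vanish in the essential spectrum I}, Math. Ann. 346 (2010), 795--828.

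\bibitem{Kum13} H. Kumura, \emph{Limiting absorption principle on manifolds having ends with various measure growth rate limits}, Proc. Lond. Math. Soc. 107 (2013), 517--548.

\bibitem{Liu} W. Liu, \emph{Growth of the eigensolutions of Laplacians on Riemannian manifolds I: construction of energy function}, arXiv preprint, September 2017.

\bibitem{Morawetz} C. Morawetz, \emph{The decay of solutions of the exterior initial-boundary value problem for the wave equation}, Comm. Pure Appl. Math. 14 (1961), 561--568.

\bibitem{Mourre} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981), 391--408.

\bibitem{Perelman} G. Perelman, \emph{Stability of the absolutely continuous spectrum for multidimensional Schr\"odinger operators}, Int. Math. Res. Not. (2005), no. 37.

\bibitem{Remling} C. Remling, \emph{The absolutely continuous spectrum of one-dimensional Schr\"odinger operators with decaying potentials}, Comm. Math. Phys. 193 (1998), 151--170.

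\bibitem{Roze} S. N. Roze, \emph{On the spectrum of an elliptic operator of second order}, Math. USSR Sb. 9 (1969).

\bibitem{Simon} B. Simon, \emph{Schr\"odinger operators in the twenty-first century}, Mathematical Physics 2000, Imperial College Press, 2000, 283--288.

\end{thebibliography}

\end{document}
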